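\documentclass{article}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\tp}{^\top}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cond}[theo]{Condition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}

\title{A Constraint Dissolving Approach to Weierstrass and Jackson Theorems for Maps into the Stiefel Manifold}
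\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximation of maps into the Stiefel manifold by polynomial maps that satisfy the orthogonality constraints exactly. Using the constraint dissolving mapping of Hu, Xiao, Liu and Toh, we prove counterparts of the theorems of Weierstrass and Jackson. First, for frames in $\R^n$ with $n\ge3$, if the feasible polynomial maps separate the points of a compact domain, then a continuous map is a limit of such maps if and only if it is homotopic to one. We deduce that polynomial maps are dense in $C^\infty(\Sph^m,\Sph^m)$ for every $m\ge2$, a property previously established for rational maps. Second, every loop of H\"older--Zygmund smoothness $\alpha>0$ in $\mathrm{SU}(n)$, or in a homogeneous space of any compact semisimple group, is approximated by polynomial loops of degree $D$ with error $O(D^{-\alpha})$. This is the optimal order, and it closes the gap left by Oswald and Shingel. For maps homotopic to polynomial ones, the same order holds on the $d$-torus when $n\ge2^d+2$, and on every compact real algebraic set when $n$ is large.
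\end{abstract}

\section{Introduction}

This paper is concerned with the following best approximation problem with orthogonality constraints,
\begin{equation}\label{BAP}\tag{BAP}
\begin{aligned}
E_D(F):=\inf_{P}\quad&\max_{x\in K}|F(x)-P(x)|\\
\text{s. t.}\quad&P\text{ is an $n\times p$ polynomial matrix of degree at most }D,\\
&P(x)\tp P(x)=I_p\quad\text{for all }x\in K.
\end{aligned}
\end{equation}
Here $K\subset\R^N$ is compact, and $F$ is a continuous map from $K$ to the Stiefel manifold $\St_{n,p}:=\{X\in\R^{n\times p}:X\tp X=I_p\}$. The target is the unit sphere $\Sph^{n-1}$ when $p=1$ and the group $\mathrm{O}(n)$ when $p=n$. We also treat $\mathrm{SU}(n)$ and other homogeneous targets.

When $K$ is a circle or a torus, the feasible points of \ref{BAP} and of its complex version describe paraunitary filter banks with finite impulse response \cite{Vai}, quantum signal processing sequences \cite{LC,Haah} and compactly supported Wannier bases \cite{Read}. The degree then measures the length of the filter, the number of queries or the size of the support. When $K$ is a sphere and $p=1$, the feasible points are the polynomial maps between spheres, which also arise in rigidity problems for negatively curved manifolds \cite{CL}.

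Without the orthogonality constraints, Weierstrass's theorem gives $E_D(F)\to0$, and Jackson's theorem gives $E_D(F)=O(D^{-\alpha})$ for $F$ of smoothness $\alpha$. The constraints impose quadratic equations on the coefficients of $P$, and in several variables these equations can far outnumber the coefficients. Two questions arise.
\begin{enumerate}
\item[(Q1)] For which $F$ does $E_D(F)$ tend to zero? In particular, are polynomial maps dense among the self-maps of a sphere?
\item[(Q2)] Does the order $O(D^{-\alpha})$ survive the constraints? In particular, does it hold for loops in $\mathrm{SU}(n)$?
\end{enumerate}

\subsection{Existing works}

\paragraph{Polynomial maps between spheres}
Wood \cite{Wood} proved that every polynomial map $\Sph^d\to\Sph^m$ is constant if $m<2^j\le d$ for some integer $j$. He also realized every Brouwer degree by a polynomial self-map of an odd-dimensional sphere, and Turiel \cite{Tur} realized every odd degree in even dimensions. Loday \cite{Lod} showed that polynomial maps from the $m$-torus to $\Sph^m$ are null homotopic for $m\ge2$. The survey \cite{ABH} discusses the history of polynomial representatives. These results concern existence and homotopy classes. To our knowledge, the density of polynomial self-maps of $\Sph^m$ has not been established for any $m\ge2$. It fails for $m=1$, where the only such maps are $z\mapsto cz^k$ with $|c|=1$ and $k\in\Z$.

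\paragraph{Approximation by regular maps}
A regular map is a rational map whose denominator has no zero on the domain. Bochnak and Kucharz \cite{BK} proved that a map from a real algebraic variety into a homogeneous space of a linear real algebraic group is a limit of regular maps exactly when it is homotopic to a regular map. They deduced that regular maps are dense in $C^\infty(\Sph^m,\Sph^m)$. Banecki \cite{Ban} found regular representatives for further homotopy classes. The proof in \cite{BK} uses rational parametrizations such as the Cayley transform. These have no polynomial counterpart, since a polynomial map from a Euclidean space into a compact set is constant.

\paragraph{Polynomial loops}
Polynomial loops are dense in the loop group of a compact semisimple Lie group \cite[Proposition 3.5.3]{PS}. Oswald and Shingel \cite{OS1} raised the problem of finding the correct rate. For loops in $\mathrm{SU}(n)$ of smoothness $\alpha$ they obtained $O(D^{-\alpha/(1+\alpha)})$ when $\alpha>1/2$. With splitting methods of higher order they reached $O(D^{-\alpha+\delta})$ for every $\delta>0$ when $\alpha>1$ \cite{OS2}. Shingel \cite{Shi} studied the orthogonal groups. We know of no earlier result that removes $\delta$ for general loops, or that gives the optimal order in several variables.

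\subsection{Motivation}

An unconstrained approximant with error $\varepsilon$ violates the constraints by $O(\varepsilon)$. Projecting it onto the manifold restores feasibility, but the result is no longer a polynomial. A second remedy, standard in quantum signal processing \cite{LC,Haah}, is to shrink a polynomial $a$ until $|a|\le1$ and to append coordinates $q$ with $|q|^2=1-|a|^2$. The result is a polynomial, but the new coordinates have size $\sqrt\varepsilon$, so half of the exponent is lost.

For nonsmooth optimization over $\St_{n,p}$, Hu, Xiao, Liu and Toh \cite{HXLT} replace the projection by the constraint dissolving mapping
\begin{equation}\label{eq:A}
\A(X):=\frac18X\left(15I_p-10X\tp X+3(X\tp X)^2\right),
\end{equation}
which is also one step of a classical orthogonalization method \cite{BB}. It acts on singular values through
\[
\psi(s):=\frac18\left(15s-10s^3+3s^5\right),\qquad\psi'(s)=\frac{15}8(1-s^2)^2 .
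\]
Their analysis rests on two facts: $\A$ cubes the feasibility violation, and $\A$ is a homeomorphism.

We put these facts to a different use. For (Q2), a fixed number of applications of $\A$ makes the violation much smaller than $\varepsilon^2$ and multiplies the degree only by a constant. Appending coordinates then costs $O(\varepsilon)$. For (Q1), the first fact says that $(1-s^2)^3$ divides $1-\psi(s)^2$, and the monotonicity of $\psi$ makes the quotient nonnegative on the whole real line. The quotient is therefore the squared modulus of a complex polynomial, and the spare factors of $1-s^2$ can cancel the denominator of a rational isometry. This produces polynomial self-maps of spheres that are neither even nor odd, which our density argument requires.

\subsection{Contribution}

For (Q1), let $n\ge3$ and suppose that the polynomial maps $K\to\Sph^{n-1}$ separate the points of $K$. We prove that $E_D(F)\to0$ if and only if $F$ is homotopic to a polynomial map, and that the separation hypothesis is necessary for this equivalence (Theorem \ref{thm:SW}). When $K$ is a sphere, a single nonconstant polynomial map suffices. Moreover, polynomial maps are dense in $C^\infty(\Sph^d,\Sph^m)$ whenever $m\ge\max\{d,2\}$, and in $C^\infty(\Sph^3,\Sph^2)$ (Theorem \ref{thm:spheres}). Hence the density theorem of \cite{BK} for self-maps of spheres holds without denominators in every dimension $m\ge2$.

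For (Q2), we prove the order $O(D^{-\alpha})$ for all $\alpha>0$ and all loops of smoothness $\alpha$ in homogeneous spaces of compact semisimple groups. This order characterizes the smoothness class (Corollary \ref{cor:loops}), which settles the problem of \cite{OS1,OS2}. For maps homotopic to polynomial ones, we obtain the same order on the $d$-torus when $n\ge2^d+2$, and on any compact real algebraic set when $n$ exceeds a constant that depends only on the set (Theorem \ref{thm:Jackson}).

\subsection{Notations}

We identify $\C^k$ with $\R^{2k}$. The real inner product is $\inner{\cdot,\cdot}$, the Euclidean or Frobenius norm is $|\cdot|$, and its supremum over the domain is $\norm{\cdot}_\infty$. A polynomial is always a polynomial in the real coordinates, so it may involve complex conjugates. With $e_1,\dots,e_n$ the standard basis and $v$ a unit vector in $\R^n$ or $\C^n$, we put
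\[
J_{ij}:=e_ie_j\tp-e_je_i\tp,\qquad R(v):=I_n-2vv^* .
\]
The torus $\T^d:=(\Sph^1)^d\subset\R^{2d}$ has angular coordinates $\theta$, and the polynomials on it are the trigonometric polynomials. For $g=\sum_k\hat g(k)e^{\ii k\cdot\theta}$ we write $\norm{g}_W:=\sum_k|\hat g(k)|$. This norm is submultiplicative. Constants implied by $O(\cdot)$ do not depend on $D$.

\subsection{Organization}

Section 2 fixes the definitions and lists the known results that we use. Section 3 relates approximation to homotopy and answers (Q1). Section 4 constructs approximants of optimal order and answers (Q2). Section 5 records what remains open.

\section{Preliminaries}

\subsection{Definitions}

\begin{defin}
Let $G$ be a closed subgroup of a unitary group, with Lie algebra $\mathfrak g$. A $G$-orbit is an orbit $Y$ of a continuous orthogonal representation of $G$ on a Euclidean space. We denote by $\Pol(K,Y)$ the set of restrictions to $K$ of polynomial maps that send $K$ into $Y$. For a continuous map $F:K\to Y$, the quantity $E_D(F)$ is the infimum of $\norm{F-P}_\infty$ over all $P\in\Pol(K,Y)$ of degree at most $D$.
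\end{defin}

For example, $\St_{n,p}$ is an $\mathrm O(n)$-orbit, and $G$ is itself a $G$-orbit. Every orbit is a compact smooth submanifold, so the nearest point projection onto $Y$ is smooth near $Y$. Consequently, uniformly close maps into $Y$ are homotopic, and every uniform limit of maps in $\Pol(K,Y)$ is homotopic to a polynomial map.

\begin{defin}
A family of maps on $K$ separates points if any two distinct points have different images under some member. When $K$ is a smooth manifold, the family separates tangent vectors if each nonzero tangent vector has a nonzero image under the differential of some member.
\end{defin}

\begin{defin}
For $\alpha>0$, the H\"older--Zygmund class $\Lambda^\alpha(K)$ consists of the restrictions to $K$ of bounded continuous functions on $\R^N$ whose differences of order $\lfloor\alpha\rfloor+1$ and step $h$ are uniformly $O(|h|^\alpha)$. A map is of class $\Lambda^\alpha$ if its coordinates are.
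\end{defin}

For noninteger $\alpha$ this is the usual H\"older class. On $\T^d$ it is the periodic H\"older--Zygmund class.

\subsection{Known results}

\begin{prop}\label{prop:known}
The following statements hold.
\begin{enumerate}
\item {\rm(Jackson, Bernstein, Zygmund; see \cite{Nik}.)} Every $f\in\Lambda^\alpha(K)$ is within $O(D^{-\alpha})$ of a polynomial of degree at most $D$, uniformly on $K$. On $\T^d$ the converse holds.
\item {\rm(\cite[Section 8.6]{Hor}.)} If $F:K\to\R^k$ is of class $\Lambda^\alpha$ and $\tau$ is smooth near $F(K)$, then $\tau\circ F$ is of class $\Lambda^\alpha$.
\item {\rm(\cite[Section III.4]{BtD}.)} The entries of a continuous finite-dimensional representation of a closed subgroup of a unitary group are polynomials in the real and imaginary parts of the entries of the group element.
\item {\rm(\cite{Sch}.)} A polynomial that is positive on a compact real algebraic set agrees on that set with a sum of squares of polynomials.
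\item {\rm(\cite{Wood,Tur}.)} If $m$ is odd or $k$ is odd, then $\Pol(\Sph^m,\Sph^m)$ contains a map of Brouwer degree $k$.
\end{enumerate}
\end{prop}

\section{Theoretical Properties}

\subsection{Preliminary lemmas}

We begin with the form of constraint dissolving that we need. The factorization behind its first part is \cite[Proposition 3.1]{HXLT}. It also belongs to the family of identities used by Turiel \cite{Tur} to construct maps of odd degree. Define
\[
\chi(s):=\frac18\left(8-3s^2+\ii\sqrt{15}\,s\right),\qquad H(s,v):=(1-s)\chi(s)v\qquad(s\in\R,\ v\in\C^k).
\]

\begin{lem}\label{lem:dissolve}
The following statements hold.
\begin{enumerate}
\item For every $s\in\R$, we have $1-\psi(s)^2=(1-s^2)^3|\chi(s)|^2$.
\item Let $a\in\C=\R^{2\times1}$ satisfy $\big||a|^2-1\big|\le\frac12$. Then $\A(a)$ is a positive multiple of $a$, and $\big||\A(a)|^2-1\big|\le\big||a|^2-1\big|^3$.
\item If $s^2+|v|^2=1$, then $\psi(s)^2+(1+s)^2|H(s,v)|^2=1$.
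\end{enumerate}
\end{lem}

\begin{proof}
Put $y=s^2$. Expanding both sides gives
\[
64-y(15-10y+3y^2)^2=(1-y)^3(9y^2-33y+64).
\]
Since $9y^2-33y+64=(8-3y)^2+15y=64|\chi(s)|^2$, the first statement follows. For the second, note that $\A(a)=\psi(|a|)a/|a|$, that $\psi>0$ on $(0,\infty)$, and that $|\chi(s)|\le1$ for $s^2\le11/3$. For the third, we have $(1+s)^2|H(s,v)|^2=(1-s^2)^3|\chi(s)|^2$, and the first statement applies.
\end{proof}

The next lemma reduces both questions to maps with values in one-parameter subgroups. Its proof is a version of Gromov's spray argument, as used in \cite{BK}. A factorization of this kind is also the first step in \cite{OS1}.

\begin{lem}\label{lem:factor}
Let $Y$ be a $G$-orbit and let $\Xi\subset\mathfrak g$ span $\mathfrak g$. Let $\mathcal F$ be one of the classes $C^0$, $\Lambda^\alpha$, $C^\infty$. If $F:K\to Y$ is of class $\mathcal F$ and is homotopic to $P\in\Pol(K,Y)$, then
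\begin{equation}\label{eq:factor}
F(x)=e^{\phi_1(x)\xi_1}\cdots e^{\phi_L(x)\xi_L}P(x)\qquad(x\in K)
\end{equation}
for some $\xi_1,\dots,\xi_L\in\Xi$ and real functions $\phi_1,\dots,\phi_L$ of class $\mathcal F$.
\end{lem}

\begin{proof}
Choose a basis $\eta_1,\dots,\eta_r$ of $\mathfrak g$ in $\Xi$. For $y\in Y$, the linear map $\tau\mapsto\sum_j\tau_j\eta_jy$ sends $\R^r$ onto the tangent space of $Y$ at $y$. The orthogonal complements of the kernels of these maps form a smooth vector bundle over $Y$ of rank $\dim Y$. On this bundle, consider
\[
(y,\tau)\longmapsto\big(y,\ e^{\tau_1\eta_1}\cdots e^{\tau_r\eta_r}y\big)\in Y\times Y .
\]
This map sends the zero section bijectively onto the diagonal, and its differential is invertible along the zero section. As $Y$ is compact, it is a diffeomorphism between neighborhoods of these two sets. Hence there are $\delta>0$ and smooth functions $\tau_j$ such that
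\begin{equation}\label{eq:tau}
y'=e^{\tau_1(y,y')\eta_1}\cdots e^{\tau_r(y,y')\eta_r}y\qquad\text{for }y,y'\in Y\text{ with }|y-y'|<\delta .
\end{equation}
The nearest point projection extends each $\tau_j$ smoothly to an open subset of the ambient space.

By sampling the homotopy, we find continuous maps $P=F_0,F_1,\dots,F_l=F$ into $Y$ with $\norm{F_i-F_{i-1}}_\infty<\delta/2$. For $0<i<l$, replace $F_i$ by the projection onto $Y$ of a sufficiently close unconstrained polynomial approximant. Then all $F_i$ are of class $\mathcal F$, and consecutive maps differ by less than $\delta$. The functions $\tau_j(F_{i-1},F_i)$ are of class $\mathcal F$, by Proposition \ref{prop:known}(2) in the case of $\Lambda^\alpha$. Applying \eqref{eq:tau} to each consecutive pair gives \eqref{eq:factor}.
\end{proof}

\subsection{Separating antipodal points}

We will build orthogonal polynomial matrices from the reflections $R(V)$, where $V$ is a polynomial unit vector. A reflection does not distinguish $V$ from $-V$. Composing $V$ with the maps of Wood or Turiel does not help, because those maps are homogeneous and hence even or odd. The following proposition removes this obstacle. In both cases of its proof, the factor $(1+s)^2$ in Lemma \ref{lem:dissolve}(3) absorbs a polynomial matrix that multiplies lengths by $1+s$.

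\begin{prop}\label{prop:Psi}
For every $m\ge2$ there are $\Psi\in\Pol(\Sph^m,\Sph^m)$ and $x_0\in\Sph^m$ such that $\Psi(-x_0)\ne\pm\Psi(x_0)$. When $m$ is even, $\Psi$ can be chosen with Brouwer degree $-2$.
\end{prop}

\begin{proof}
\emph{Case 1: $m=2k+1$ with $k\ge1$.} Write $x=(u,w)\in\C\times\C^k$ and define
\[
t=|u|^2,\qquad\nu=1-t+t^2,\qquad s=2\nu-1,\qquad v=2\big(1-e^{\ii\pi/3}t\big)\bar uw .
\]
On the sphere we have $|v|^2=4\nu t(1-t)=4\nu(1-\nu)=1-s^2$. The vector $b=(1-t,u,0,\dots,0)\in\R\times\C^k$ satisfies $|b|^2=\nu$. Therefore the real matrix $T_x=2(\nu I_{2k+1}-2bb\tp)$ multiplies lengths by $2\nu=1+s$. By Lemma \ref{lem:dissolve}(3), the polynomial map
\[
\Psi(x):=\Big(\psi(s),\ T_x\big(0,H(s,v)\big)\Big)\in\R\times(\R\times\C^k)
\]
sends $\Sph^m$ into $\Sph^m$.

Take $x_0=(u,w)$ with $u=1/\sqrt2$ and $w=(w_1,0,\dots,0)$, where $|w_1|=1/\sqrt2$. Then $t=s=1/2$ and $H(s,v)=(h,0,\dots,0)$ with $h\ne0$. Choose the argument of $w_1$ so that $h>0$. Replacing $x_0$ by $-x_0$ leaves $t$, $s$ and $v$ unchanged and changes the sign of $u$ in $b$. Thus the first two coordinates of $\Psi(\pm x_0)$ are $\psi(1/2)$ and $\mp\sqrt2\,h$. Both are nonzero, so $\Psi(-x_0)\ne\pm\Psi(x_0)$.

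\emph{Case 2: $m=2k$ with $k\ge1$.} Write $x=(w,s)\in\C^k\times\R$. For $\zeta\in\C^k$ define
\[
T_x\zeta:=(1+s)(\zeta,0)-\inner{w,\zeta}\,(w,1+s).
\]
From $|w|^2=1-s^2$ we get $\inner{(w,1+s),x}=1+s$ and $|(w,1+s)|^2=2(1+s)$. It follows that
\begin{equation}\label{eq:T}
\inner{T_x\zeta,x}=0,\qquad\inner{T_x\zeta,T_x\zeta'}=(1+s)^2\inner{\zeta,\zeta'} .
\end{equation}
Let $\rho$ be the real reflection of $\C^k$ that conjugates the first coordinate. By \eqref{eq:T} and Lemma \ref{lem:dissolve}(3), the polynomial map
\[
\Psi(x):=\psi(s)\,x+T_xH(s,\rho w)
\]
sends $\Sph^m$ into $\Sph^m$.

To find its Brouwer degree, consider $\Psi_0(x):=s\,x+(1+s)^{-1}T_x\rho w$. The second term has length $|w|$, so it extends continuously by zero to $s=-1$, and $\Psi_0$ is a continuous self-map of $\Sph^m$. By \eqref{eq:T},
\[
\inner{\Psi(x),\Psi_0(x)}=s\psi(s)+(1-s^2)^2\,\mathrm{Re}\,\chi(s)\ge0 .
\]
The two maps are never antipodal, so they are homotopic. Since $\inner{\Psi_0(x),x}=s$, the only fixed point of $\Psi_0$ is the pole $(0,1)$. In the local coordinate $w$ at this pole, $\Psi_0$ has the form $w\mapsto w+\rho w+O(|w|^3)$. The fixed point index is thus $\det(-\rho)=-1$. The Lefschetz--Hopf formula gives $1+\deg\Psi_0=-1$, so $\Psi$ has Brouwer degree $-2$.

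Suppose that $\Psi(-x)=\pm\Psi(x)$ for every $x$. The sign is constant by connectedness, and it is positive because $\Psi$ sends both poles to $(0,1)$. The antipodal map of $\Sph^{2k}$ has degree $-1$, so $\Psi$ would have degree zero. This contradiction completes the proof.
\end{proof}

\subsection{Relationships between approximation and homotopy}

The next proposition studies the one-parameter subgroups in the closure of the polynomial maps. This device comes from the density proof for loops in \cite{PS}.

\begin{prop}\label{prop:exp}
Let $n\ge3$, let $r\ge0$ be an integer, and suppose that $\Pol(K,\Sph^{n-1})$ separates points. If $r\ge1$, suppose also that $K$ is a compact smooth submanifold without boundary and that $\Pol(K,\Sph^{n-1})$ separates tangent vectors. Then for all real $\phi\in C^r(K)$ and all $i\ne j$, the map $e^{\phi J_{ij}}$ is a $C^r$ limit of maps in $\Pol(K,\mathrm O(n))$.
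\end{prop}

\begin{proof}
Let $\Gamma$ be the closure of $\Pol(K,\mathrm O(n))$ in the Banach algebra $C^r(K,\R^{n\times n})$. It is a group under pointwise multiplication, and it contains the constant orthogonal matrices. Define
\[
\mathcal L:=\big\{W\in C^r(K,\R^{n\times n}):\ W\tp=-W,\ e^{tW}\in\Gamma\text{ for all }t\in\R\big\}.
\]
This set is closed, contains the constant skew-symmetric matrices, and is invariant under conjugation by $\Gamma$. It is a linear space by the Lie--Trotter formula $e^{W+W'}=\lim_{k\to\infty}(e^{W/k}e^{W'/k})^k$, which holds in every Banach algebra. Differentiating $e^{tW}W'e^{-tW}$ at $t=0$ shows that $\mathcal L$ is closed under commutators.

Let $\mathcal B:=\{\phi\in C^r(K):\phi J_{12}\in\mathcal L\}$. Conjugation by permutation matrices shows that, for any $i\ne j$, we have $\phi J_{ij}\in\mathcal L$ if and only if $\phi\in\mathcal B$. Since $n\ge3$ and $[\phi J_{12},\phi'J_{23}]=\phi\phi'J_{13}$, the space $\mathcal B$ is a closed subalgebra of $C^r(K)$ containing the constants. We have to prove that $\mathcal B=C^r(K)$.

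For $W\in\mathcal L$ and $i\ne j$, averaging over diagonal sign matrices gives
\[
W_{ij}J_{ij}=2^{-n}\sum_{\sigma\in\{\pm1\}^n}\sigma_i\sigma_j\,\mathrm{Diag}(\sigma)\,W\,\mathrm{Diag}(\sigma)\in\mathcal L .
\]
So all entries of $W$ belong to $\mathcal B$. Now let $V\in\Pol(K,\Sph^{n-1})$. Then $R(V)\in\Gamma$, and hence $R(V)J_{12}R(V)\in\mathcal L$. The $(1,3)$ entry of this matrix is
\[
(1-2V_1^2)(-2V_2V_3)-4V_1^2V_2V_3=-2V_2V_3 .
\]
Applying this to $QV$ for constant $Q\in\mathrm O(n)$, we obtain $V_iV_j\in\mathcal B$ and $V_i^2-V_j^2\in\mathcal B$ for all $i\ne j$. Since $\sum_iV_i^2=1$, every entry of $VV\tp$ belongs to $\mathcal B$.

We claim that the maps $VV\tp$ separate points. Given $x\ne x'$, choose $V$ with $V(x)\ne V(x')$. If $V(x')\ne-V(x)$, then $VV\tp$ separates the two points. Otherwise, take $\Psi$ and $x_0$ from Proposition \ref{prop:Psi} with $m=n-1$, choose $Q\in\mathrm O(n)$ with $QV(x)=x_0$, and replace $V$ by $\Psi\circ(QV)$. This proves the claim. For $r=0$, the Stone--Weierstrass theorem now gives $\mathcal B=C^0(K)$.

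Let $r\ge1$. If $\dot V$ is the derivative of $V$ along a tangent vector, then $(\dot VV\tp+V\dot V\tp)V=\dot V$. So the maps $VV\tp$ also separate tangent vectors. By compactness, finitely many of them define an immersion of $K$. An immersion separates all sufficiently close pairs of distinct points, and finitely many further maps separate the remaining pairs. We obtain a smooth embedding $\iota$ of $K$ into a Euclidean space, with coordinates in $\mathcal B$. Every $\phi\in C^r(K)$ has the form $g\circ\iota$ for a $C^r$ function $g$ on that space, and $g$ is a $C^r$ limit of polynomials on a cube containing $\iota(K)$. Hence $\phi\in\mathcal B$.
\end{proof}

\begin{theo}\label{thm:SW}
Let $K\subset\R^N$ be compact, $n\ge3$ and $1\le p\le n$. The following statements are equivalent.
\begin{enumerate}
\item[\rm(a)] The family $\Pol(K,\Sph^{n-1})$ separates points.
\item[\rm(b)] A continuous map $F:K\to\St_{n,p}$ satisfies $E_D(F)\to0$ if and only if it is homotopic to a map in $\Pol(K,\St_{n,p})$.
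\end{enumerate}
Moreover, suppose that $K$ is a smooth submanifold without boundary and that $\Pol(K,\Sph^{n-1})$ separates points and tangent vectors. Then every smooth map $K\to\St_{n,p}$ that is homotopic to a polynomial map is a $C^\infty$ limit of maps in $\Pol(K,\St_{n,p})$.
\end{theo}

\begin{proof}
Assume (a). The homotopy condition is necessary, as noted in Section 2. If $F$ is homotopic to a polynomial map $P$, apply Lemma \ref{lem:factor} with $G=\mathrm O(n)$ and $\Xi=\{J_{ij}:i\neq j\}$. By Proposition \ref{prop:exp}, each exponential factor in \eqref{eq:factor} is a uniform limit of maps in $\Pol(K,\mathrm O(n))$. The products of these approximants with $P$ lie in $\Pol(K,\St_{n,p})$ and converge to $F$. In the smooth case the same argument works in $C^r$ for every $r$, which proves the last assertion.

Assume (b), and let $x\ne x'$. Choose a continuous $\phi$ with $\phi(x)=0$ and $\phi(x')=\pi$. The first $p$ columns of $e^{\phi J_{12}}$ define a map homotopic to a constant, whose first column takes the values $e_1$ and $-e_1$ at the two points. The first column of a close polynomial approximant separates $x$ from $x'$.
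\end{proof}

For a spherical domain, the separation hypothesis reduces to the existence of one nonconstant map.

\begin{theo}\label{thm:spheres}
Let $d\ge1$ and $m\ge2$.
\begin{enumerate}
\item Either every map in $\Pol(\Sph^d,\Sph^m)$ is constant, or the closure of $\Pol(\Sph^d,\Sph^m)$ in $C^\infty(\Sph^d,\Sph^m)$ consists of all smooth maps that are homotopic to polynomial maps.
\item If $d\le m$, or if $(d,m)=(3,2)$, then $\Pol(\Sph^d,\Sph^m)$ is dense in $C^\infty(\Sph^d,\Sph^m)$, and hence in $C^0(\Sph^d,\Sph^m)$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $V\in\Pol(\Sph^d,\Sph^m)$ be nonconstant. For the first statement it suffices to check the separation hypotheses of Theorem \ref{thm:SW}. If $d\le m$, the inclusion $\Sph^d\subset\Sph^m$ satisfies both. So let $d>m\geq2$. The differential of $V$ is nonzero on some unit tangent vector, and $\mathrm O(d+1)$ acts transitively on unit tangent vectors. Hence tangent vectors are separated.

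Call a pair of points inseparable if every map in $\Pol(\Sph^d,\Sph^m)$ takes the same value at both. Polynomial self-maps of $\Sph^d$, including the orthogonal ones, send inseparable pairs to inseparable pairs. In particular, inseparability depends only on the angle between the points. Suppose that some angle $\vartheta\in(0,\pi]$ is inseparable. If $\vartheta=\pi$, apply the map $\Psi$ of Proposition \ref{prop:Psi} on $\Sph^d$ to the pair $\pm x_0$. This gives an inseparable angle in $(0,\pi)$, so we may assume $\vartheta<\pi$. All points at angle $\vartheta$ from a given point are then mutually inseparable. They form a sphere of positive dimension and radius, so every sufficiently small angle is inseparable. Thus $V$ is locally constant, a contradiction.

For the second statement, it remains to see that every homotopy class contains a polynomial map. If $d<m$, all maps are null homotopic. If $d=m$, the classes are determined by the Brouwer degree, and Proposition \ref{prop:known}(5) covers odd $m$. For even $m$, write a nonzero integer as $(-2)^jk$ with $k$ odd, and compose a polynomial map of degree $k$ with the $j$-th iterate of $\Psi$. Constants cover degree zero. Finally, the Hopf map $\Sph^3\to\Sph^2$ is a nonconstant quadratic map, and composition with it is a bijection from $\pi_3(\Sph^3)$ to $\pi_3(\Sph^2)$.
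\end{proof}

\begin{rmk}
Statement (a) of Theorem \ref{thm:SW} holds for every compact subset of a product of spheres of dimensions less than $n$, by projection onto the factors. This includes all tori and the manifolds $\St_{n,p}$ themselves. The homotopy condition cannot be dropped. Indeed, Theorem \ref{thm:SW} and Loday's theorem \cite{Lod} show that for $m\ge2$ the uniform closure of $\Pol(\T^m,\Sph^m)$ consists exactly of the maps of degree zero.
\end{rmk}

\section{Approximation Methods}

In this section we construct feasible approximants of optimal order. We first treat maps into a great circle of a sphere, and then pass to general maps through Lemma \ref{lem:factor}.

\subsection{Preliminaries}

In one variable, the Fej\'er--Riesz theorem supplies the coordinates to be appended. In several variables we must bound both the number of squares and their degree. Constraint dissolving will reduce this task to polynomials that are very close to a constant. For those, a fixed point argument suffices, in the spirit of G\"unther's perturbation method for isometric embeddings \cite{Gun}.

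\begin{lem}\label{lem:squares}
Let $g$ be a real trigonometric polynomial on $\T^d$ with frequencies in $[-M,M]^d$, and suppose that $\norm{g-1}_W\le2^{-d}$. Then $g$ is a sum of $2^d$ squares of real trigonometric polynomials with frequencies in $[-M,M]^d$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the space of real trigonometric polynomials with frequencies in $[-M,M]^d$. Let $\sigma$ range over the $r=2^{d-1}$ vectors in $\{\pm1\}^d$ with $\sigma_1=1$, and set
\[
B_\sigma:=\{k\in\Z^d:\ 0\le\sigma_ik_i\le M\text{ for all }i\}.
\]
Each pair $\{k,-k\}$ of nonzero frequencies in $[-M,M]^d$ has a member in some $B_\sigma$. For each pair, select one such member and one such $\sigma$, and let $A_\sigma\subset B_\sigma$ be the set of members assigned to $\sigma$. For $v\in\mathcal V$ define
\[
L_\sigma v:=\frac{\hat v(0)}{2r}+\sum_{k\in A_\sigma}\hat v(k)e^{\ii k\cdot\theta}.
\]
Since $\hat v(-k)=\overline{\hat v(k)}$, we have
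\begin{equation}\label{eq:L}
\sum_\sigma2\,\mathrm{Re}\,L_\sigma v=v,\qquad\sum_\sigma\norm{L_\sigma v}_W=\frac12\norm{v}_W .
\end{equation}
Moreover $|L_\sigma v|^2\in\mathcal V$, because $B_\sigma-B_\sigma\subset[-M,M]^d$. Thus
\[
\Phi(v):=r(g-1)-\sum_\sigma|L_\sigma v|^2
\]
maps $\mathcal V$ into itself. If $\norm{v}_W\le1$ and $\norm{v'}_W\le1$, then \eqref{eq:L} gives $\norm{\Phi(v)}_W\le\frac12+\frac14$ and
\[
\norm{\Phi(v)-\Phi(v')}_W\le\sum_\sigma\norm{L_\sigma(v-v')}_W\big(\norm{L_\sigma v}_W+\norm{L_\sigma v'}_W\big)\le\frac12\norm{v-v'}_W .
\]
So $\Phi$ has a fixed point $v$ in the unit ball. For this $v$,
\[
\sum_\sigma|1+L_\sigma v|^2=r+v+\sum_\sigma|L_\sigma v|^2=rg .
\]
The real and imaginary parts of the functions $r^{-1/2}(1+L_\sigma v)$ are the required $2^d$ polynomials.
\end{proof}

We consider two kinds of domain. The integer $\mu$ will be the number of appended coordinates, and $\widehat K$ will be the set on which the unconstrained approximation is made.

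\begin{cond}\label{cond:K}
One of the following holds.
\begin{enumerate}
\item $K=\widehat K=\T^d$ and $\mu=2^d$.
\item $K$ is a compact subset of $\widehat K=[-1,1]^d$, each $1-x_i^2$ agrees on $K$ with a sum of $\kappa$ squares of polynomials, and $\mu=(2\kappa+2)^d$.
\end{enumerate}
\end{cond}

By Proposition \ref{prop:known}(4), every compact real algebraic set satisfies Condition \ref{cond:K}(2) once it is scaled into the open cube. Scaling changes neither degrees nor smoothness. The sphere $\Sph^{d-1}$ satisfies the condition with $\kappa=d-1$, so that $\mu=(2d)^d$.

\subsection{Convergence properties of the constraint dissolving method}

Let $\phi\in\Lambda^\alpha(K)$ be real. By definition it extends to a function in $\Lambda^\alpha(\widehat K)$. By Proposition \ref{prop:known}(1) and (2), there is $C_0>0$ such that $e^{\ii\phi}$ has complex-valued polynomial approximants of degree at most $D$ with error at most $C_0D^{-\alpha}$ on $\widehat K$. Algorithm \ref{alg} turns them into exact unit vectors.

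\begin{algorithm}[htbp]
\begin{algorithmic}[1]
\Require The function $\phi$, a degree $D$, and an integer $\ell$ independent of $D$ with $3^\ell\alpha>d+2\alpha$;
\State Set $\varepsilon=C_0D^{-\alpha}$ and choose $a_0$ of degree at most $D$ with $|a_0-e^{\ii\phi}|\le\varepsilon$ on $\widehat K$;
\For{$j=0,\dots,\ell-1$}
\State $a_{j+1}=\A(a_j)$;
\EndFor
\State Set $g=\varepsilon^{-2}\big(1-(1-\varepsilon^2)|a_\ell|^2\big)$;
\State Find a polynomial map $q$ into $\R^\mu$ with $|q|^2=g$ on $K$;
\State Return $V=\big(\sqrt{1-\varepsilon^2}\,a_\ell,\ \varepsilon q\big)\in\C\times\R^\mu$.
\end{algorithmic}
\caption{Feasible approximation of $(\cos\phi,\sin\phi,0,\dots,0)$.}
\label{alg}
\end{algorithm}

\begin{prop}\label{prop:circle}
Suppose that Condition \ref{cond:K} holds. For all sufficiently large $D$, the map $q$ in Algorithm \ref{alg} exists and can be chosen of degree $O(D)$. The output $V$ then belongs to $\Pol(K,\Sph^{\mu+1})$, has degree $O(D)$, and satisfies
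\[
\norm{V-(\cos\phi,\sin\phi,0,\dots,0)}_\infty\le8C_0D^{-\alpha}.
\]
\end{prop}

\begin{proof}
Assume that $\varepsilon\le1/6$. On $\widehat K$ we have $\big||a_0|^2-1\big|\le3\varepsilon\le1/2$. By Lemma \ref{lem:dissolve}(2), $a_\ell$ is a positive multiple of $a_0$ at each point, and
\begin{equation}\label{eq:violation}
\big||a_\ell|^2-1\big|\le(3\varepsilon)^{3^\ell}.
\end{equation}
Comparing both $a_\ell$ and $a_0$ with $a_0/|a_0|$, we obtain
\begin{equation}\label{eq:error}
|a_\ell-e^{\ii\phi}|\le\big||a_\ell|-1\big|+\big||a_0|-1\big|+|a_0-e^{\ii\phi}|\le5\varepsilon .
\end{equation}
The degree of $a_\ell$ is at most $5^\ell D$, so the degree of $g$ is at most $M:=2\cdot5^\ell D$.

Regard $g$ as a trigonometric polynomial on $\T^d$, substituting $x_i=\cos\theta_i$ under Condition \ref{cond:K}(2). Its frequencies lie in $[-M,M]^d$. Since $g-1=\varepsilon^{-2}(1-\varepsilon^2)(1-|a_\ell|^2)$, the bound \eqref{eq:violation} yields
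\[
\norm{g-1}_W\le(2M+1)^d\norm{g-1}_\infty=O\big(D^{\,d+2\alpha-3^\ell\alpha}\big).
\]
The exponent is negative. For large $D$, Lemma \ref{lem:squares} therefore gives $g=\sum_{j=1}^{2^d}q_j(\theta)^2$ with $q_j$ of degree at most $dM$. Under Condition \ref{cond:K}(1), this defines $q$.

Under Condition \ref{cond:K}(2), decompose each $q_j$ according to its parity in the variables $\theta_i$:
\[
q_j(\theta)=\sum_{S\subset\{1,\dots,d\}}\Big(\prod_{i\in S}\sin\theta_i\Big)\,q_{j,S}(\cos\theta_1,\dots,\cos\theta_d),
\]
where the $q_{j,S}$ are real polynomials of degree at most $dM$. Averaging over the sign changes of $\theta$ leaves $g$ unchanged and removes all cross terms. Hence
\[
g(x)=\sum_{j=1}^{2^d}\sum_S\Big(\prod_{i\in S}(1-x_i^2)\Big)q_{j,S}(x)^2\qquad\text{on }[-1,1]^d .
\]
On $K$, replace each $1-x_i^2$ by a fixed sum of $\kappa$ squares and expand. This expresses $g$ as a sum of $2^d\sum_S\kappa^{|S|}=\mu$ squares of polynomials of degree $O(D)$, and defines $q$.

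In both cases, $|V|^2=(1-\varepsilon^2)|a_\ell|^2+\varepsilon^2g=1$ on $K$. Finally, \eqref{eq:error} and $|q|^2=g\le3/2$ give
\[
|V-(e^{\ii\phi},0)|\le5\varepsilon+\big(1-\sqrt{1-\varepsilon^2}\big)+\varepsilon|q|\le8\varepsilon .\qedhere
\]
\end{proof}

\subsection{Optimal approximation order}

\begin{theo}\label{thm:Jackson}
Let $\alpha>0$ and let $Y$ be a $G$-orbit. Assume one of the following.
\begin{enumerate}
\item Condition \ref{cond:K} holds, and either $G=\mathrm O(n)$ with $n\ge\mu+2$ or $G=\mathrm{SU}(n)$ with $2n\ge\mu+2$.
\item $K=\T^1$ and $\mathfrak g$ is semisimple.
\end{enumerate}
If $F:K\to Y$ is of class $\Lambda^\alpha$ and is homotopic to a map in $\Pol(K,Y)$, then
\[
E_D(F)=O(D^{-\alpha}).
\]
When $K$ is a torus, the converse also holds.
\end{theo}

\begin{proof}
Call $\xi\in\mathfrak g$ admissible if, for every real $\phi\in\Lambda^\alpha(K)$, the map $e^{\phi\xi}$ is within $O(D^{-\alpha})$ of a map in $\Pol(K,G)$ of degree $O(D)$. Conjugates of admissible elements by $G$ are admissible. We first show that the admissible elements span $\mathfrak g$.

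In the first case, a direct computation gives
\[
e^{\phi J_{12}}=R(e_1)R(v),\qquad v=\cos(\phi/2)\,e_1+\sin(\phi/2)\,e_2 .
\]
Apply Proposition \ref{prop:circle} to $\phi/2$. By the assumption on $n$, there is a real linear isometry from $\R^{\mu+2}$ into $\R^n$, or into $\C^n$ respectively, that sends the first two basis vectors to $e_1$ and $e_2$. We obtain polynomial unit vectors $V$ of degree $O(D)$ with $\norm{V-v}_\infty=O(D^{-\alpha})$. The matrix $R(e_1)R(V)$ is orthogonal, or unitary respectively, and has determinant one. So it belongs to $\Pol(K,G)$, and $J_{12}$ is admissible. The conjugates of $J_{12}$ under $\mathrm O(n)$ include all $J_{ij}$ with $i\neq j$. Its conjugates under $\mathrm{SU}(n)$ span a nonzero ideal of the simple Lie algebra $\mathfrak{su}(n)$. In either situation they span $\mathfrak g$.

In the second case, note that $K=\T^1$ and the group $\mathrm{SU}(2)$ fall under the first case, with $\mu=2$. A compact semisimple Lie algebra is spanned by the copies of $\mathfrak{su}(2)$ attached to its roots. Since $\mathrm{SU}(2)$ is simply connected, each copy comes from a homomorphism $\mathrm{SU}(2)\to G$. By Proposition \ref{prop:known}(3), this homomorphism is a polynomial map, so its differential sends admissible elements to admissible elements. Again the admissible elements span $\mathfrak g$.

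Now apply Lemma \ref{lem:factor} with $\Xi$ the set of admissible elements. The factorization \eqref{eq:factor} does not depend on $D$. Replace each of its $L$ exponential factors by a polynomial approximant. By Proposition \ref{prop:known}(3), the result is a map in $\Pol(K,Y)$ of degree $O(D)$. Replacing the factors one at a time shows that it differs from $F$ by $O(D^{-\alpha})$. Since $E_D(F)$ is nonincreasing in $D$, we conclude that $E_D(F)=O(D^{-\alpha})$.

Conversely, this bound implies that $F$ is homotopic to a polynomial map. On a torus it also implies that $F$ is of class $\Lambda^\alpha$, by Proposition \ref{prop:known}(1).
\end{proof}

On $\T^d$, Theorem \ref{thm:Jackson} applies to $\St_{n,p}$ for $n\ge2^d+2$ and every $p\le n$, and to $\mathrm{SU}(n)$ for $n\ge2^{d-1}+1$. For loops, the homotopy condition is always satisfied.

\begin{coro}\label{cor:loops}
Let $Y$ be a $G$-orbit with $\mathfrak g$ semisimple, for instance $\mathrm{SU}(n)$ with $n\ge2$ or $\St_{n,p}$ with $n\ge3$. For every $\alpha>0$, a continuous loop $F:\T^1\to Y$ satisfies $E_D(F)=O(D^{-\alpha})$ if and only if it is of class $\Lambda^\alpha$.
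\end{coro}

\begin{proof}
By Theorem \ref{thm:Jackson}, it suffices to show that $F$ is homotopic to a polynomial loop. The orbit map $G\to Y$ is a fiber bundle, so $F(\theta)=\gamma(\theta)F(0)$ for a path $\gamma:[0,2\pi]\to G$ that starts at the identity. The universal cover of the identity component of $G$ is compact by Weyl's theorem, and hence its exponential map is onto. Therefore $\gamma$ is homotopic, with fixed endpoints, to $\theta\mapsto e^{\theta\xi}$ for some $\xi\in\mathfrak g$. The curve $\theta\mapsto e^{\theta\xi}F(0)$ is $2\pi$-periodic and homotopic to $F$. As $\xi$ acts by a skew-symmetric operator, this curve is a finite sum of terms $c_\lambda e^{\ii\lambda\theta}$ with distinct real $\lambda$. Periodicity forces $\lambda\in\Z$ whenever $c_\lambda\ne0$, so the curve is a polynomial loop.
\end{proof}

\section{Conclusion}

We have used the constraint dissolving mapping of \cite{HXLT} to build polynomial maps that satisfy orthogonality constraints exactly. Its factorization identity yields self-maps of spheres that break the antipodal symmetry. These maps lead to a Stone--Weierstrass theorem for the Stiefel manifold and to the density of polynomial self-maps of $\Sph^m$ for all $m\ge2$. Its cubic reduction of the feasibility violation offsets the square root lost in appending coordinates. This gives the optimal Jackson order for loops, and in several variables when $n$ is large enough.

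Two matters are not settled here. We do not determine in general which homotopy classes of maps $\Sph^d\to\Sph^m$ with $d>m$ contain polynomial maps. When a nonconstant polynomial map exists, Theorem \ref{thm:spheres} reduces the density problem to this question. We also do not know whether the order $O(D^{-\alpha})$ persists for small $n$ in several variables, for example for maps $\T^2\to\mathrm{SU}(2)$ or $\Sph^2\to\Sph^2$.

\end{document}
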